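\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcoro}[bigthm]{Corollary}
\newtheorem{ques}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\om}{\omega}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{Smoothing nonnegatively curved K\"ahler currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study singular K\"ahler metrics on a compact manifold whose bisectional
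curvature is nonnegative in the sense of singular hermitian metrics, with no
assumption on the singular set. The K\"ahler-Ricci flow turns such a metric into
smooth metrics of nonnegative bisectional curvature, which converge back to it in
the Gromov-Hausdorff sense, provided that the manifold carries one smooth metric
with this property. The proviso is necessary, and it is automatic when the
singular metric is positively curved on some open set. Nonnegativity of the
curvature operator is preserved as well.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The smoothing problem asks whether a singular space of nonnegative curvature is a
limit of smooth manifolds with the same dimension and the same curvature bound.
For surfaces the answer is yes, and the Ricci flow provides a canonical
approximation \cite{Sim12,Ric18}. In higher dimension there are obstructions,
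even for Alexandrov spaces homeomorphic to spheres \cite{Kap02}.

The known positive results require extra structure. Petrunin's smoothing
conjecture concerns polyhedral spaces, see \cite{Pet03} and, for dimension three,
\cite{LMPS15}. Ricci flows with curvature control have been started from cones
and from conical or edge singularities \cite{CD20,GS18,Lav23}. They have also
been started from spaces already known to be limits of smooth manifolds
\cite{Sim12,BCRW19,LT21}.

\smallskip

We treat the K\"ahler form of the problem. The relevant curvature is then the
bisectional curvature, whose comparison geometry on singular spaces was developed
by Lott \cite{Lot21}. Let $(X,\om_X)$ be a compact connected K\"ahler manifold of
dimension $n$, and put $dd^c=i\partial\bar\partial$. The \emph{cometric} of a
hermitian metric $g$ is the function
\[
H(x,\xi)=g^{i\bar j}(x)\,\xi_i\bar\xi_j
\]
on the holomorphic cotangent bundle $T^*X$. We write $H(\alpha,\beta)$ for the
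associated sesquilinear form. Consider two conditions, both linear in $H$.
\begin{itemize}
\item[(B)] $H$ is plurisubharmonic (psh) on $T^*X$.
\item[(O)] $\sum_{j,k}\partial_j\partial_{\bar k}\,H(\alpha_j,\alpha_k)\ge0$ in
every chart, for all local holomorphic $1$-forms $\alpha_1,\dots,\alpha_n$.
\end{itemize}
For smooth $g$, they say that $TX$ is respectively Griffiths semipositive and
dual Nakano semipositive, see \cite{Ber09,Rau15}. If $g$ is moreover K\"ahler,
they say that the bisectional curvature, respectively the curvature operator, is
nonnegative. Both conditions make sense without any regularity.

\begin{defi}\label{def:main}
A \emph{singular K\"ahler metric} is a positive current $T=\om_X+dd^c\f$, with
$\f$ continuous, whose coefficients are integrable and positive definite almost
everywhere, and whose Monge-Amp\`ere measure $T^n$ is the pointwise volume form.
We say that
\begin{itemize}
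\item $T$ has \emph{nonnegative bisectional curvature} if its cometric agrees
almost everywhere with a psh function $H_0$ on $T^*X$;
\item $T$ has \emph{nonnegative curvature operator} if in addition $H_0$
satisfies (O) in the sense of distributions;
\item $T$ is \emph{positively curved somewhere} if $H_0$ is psh and
$e^{-\e|z|^2}H_0$ is psh over some coordinate ball, for some $\e>0$.
\end{itemize}
\end{defi}

When $n=1$ these are the Alexandrov surfaces of nonnegative curvature. In
general $T$ may be unbounded, and it may be singular on a dense set. In this
language the smoothing problem reads as follows.

\begin{ques}\label{ques}
Is a singular K\"ahler metric of positive, or nonnegative, bisectional curvature
a limit of smooth K\"ahler metrics of nonnegative bisectional curvature?
\end{ques}

There is a natural candidate. By \cite{ST17,GZ17,DNL17}, the current $T$ is the
initial value of a smooth K\"ahler-Ricci flow
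\begin{equation}\label{eq:krf}
\partial_t\om_t=-\Ric(\om_t),\qquad 0<t<t_{\max}.
\end{equation}
Deruelle, Guedj, Guenancia and Zeriahi \cite{DGGZ25} studied a twisted version of
this flow near $t=0$ when the logarithm of the density of $T^n$ is a difference of
quasi-psh functions. They proved estimates that are uniform down to time zero,
and Gromov-Hausdorff convergence for isolated singularities. Flows from currents
with poles are considered in \cite{DGL26}, and currents with a Ricci lower bound
are now known to define RCD spaces \cite{GSS26a,GSS26b}. These results do not
control the sign of the curvature of $\om_t$. The theorem of Bando and Mok
\cite{Ban84,Mok88} does so for smooth initial data. To apply it to $T$, however,
one would need the very approximation that Question~\ref{ques} asks for.

\subsection{Main results}

A positive answer forces $X$ to carry at least one smooth K\"ahler metric of
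nonnegative bisectional curvature. Our main result is that there is no other
obstruction. Let $d_X$ and $d_t$ be the distances of $\om_X$ and $\om_t$, and let
$d_T$ be the length distance of $T$, defined in Section~\ref{sec:GH}.

\begin{bigthm}\label{thmA}
Let $T$ be a singular K\"ahler metric of nonnegative bisectional curvature on $X$,
and let $\om_t$ be the K\"ahler-Ricci flow starting from $T$. The following are
equivalent.
\begin{enumerate}[label=$(\roman*)$]
\item $\om_t$ has nonnegative bisectional curvature for all $t\in(0,t_{\max})$.
\item $X$ admits a smooth K\"ahler metric of nonnegative bisectional curvature.
\item $TX$ is a holomorphic quotient of a flat unitary vector bundle.
\end{enumerate}
When they hold, $\om_t$ increases to $T$ as $t$ decreases to $0$, the distance
$d_T$ is bi-H\"older equivalent to $d_X$, and $d_t\to d_T$ uniformly. If moreover
$T$ has nonnegative curvature operator, then so does every $\om_t$.
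\end{bigthm}

Condition $(iii)$ holds on every homogeneous manifold. For positive curvature no
hypothesis on $X$ is needed, so that Question~\ref{ques} is settled completely in
that case.

\begin{bigthm}\label{thmB}
If $X$ carries a singular K\"ahler metric $T$ which is positively curved
somewhere, then $X$ is biholomorphic to $\PP^n$. In particular $(X,d_T)$ is the
Gromov-Hausdorff limit at time zero of a smooth K\"ahler-Ricci flow of
nonnegative bisectional curvature.
\end{bigthm}

When $T$ is smooth on a Zariski open set, the curvature need only be checked
there.

\begin{bigcoro}\label{corC}
Assume that $X$ satisfies $(iii)$. Let $T=\om_X+dd^c\f\ge c\,\om_X$, with $c>0$
and $\f$ continuous. Suppose that $T$ is smooth outside a proper analytic subset
$Z$, with nonnegative bisectional curvature (resp.\ curvature operator) there.
Then the metric completion of $(X\setminus Z,T)$ is the Gromov-Hausdorff limit at
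time zero of a smooth K\"ahler-Ricci flow on $X$ with nonnegative bisectional
curvature (resp.\ curvature operator).
\end{bigcoro}

This covers the polyhedral K\"ahler metrics on $\PP^n$ with cone angles at most
$2\pi$ (Example~\ref{exa:poly}). They are therefore limits of smooth metrics of
nonnegative sectional curvature on $\PP^n$ itself. We recall that Bamler and
Cabezas-Rivas have worked on Petrunin's conjecture using orbifold Ricci flows. We
have not been able to consult that work, and this particular example may overlap
with it.

Mok's rigidity theorem also extends to singular metrics.

\begin{bigcoro}\label{corD}
Let $T$ be a singular K\"ahler metric of nonnegative bisectional curvature on a
rational homogeneous manifold $X$. Then $X$ is a product of irreducible hermitian
symmetric spaces and $T$ is a product metric. On each factor which is not a
projective space, $T$ is smooth and symmetric.
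\end{bigcoro}

One point is left open. When $T$ is nowhere positively curved, we do not know
whether the existence of $T$ already implies $(ii)$. We also do not treat
negative lower bounds for the curvature.

\subsection{Outline of the paper}

Mollifying $T$ keeps it closed but loses the curvature condition. Mollifying
$H_0$ keeps the curvature condition but produces a metric which is not K\"ahler.
We take the second route, and construct smooth psh cometrics $P^\delta$
decreasing to $H_0$ in Section~\ref{sec:prelim}.

Section~\ref{sec:apriori} rests on the main idea of \cite{DGGZ25}. The quasi-psh
structure of the density of $T^n$ yields bounds on the flow that persist at time
zero, and the strict convexity in Jensen's inequality then turns weak convergence
into strong convergence. We apply this to the full metric tensor. Together with
an $L^1$ estimate in the spirit of \cite{BCRW19}, it places $P^\delta$, up to a
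factor close to $1$, between the cometrics of the flow at two small positive
times.

In Section~\ref{sec:comparison} we evolve $P^\delta$ by Ustinovskiy's hermitian
curvature flow, which preserves (B) and (O) \cite{Ust19,Ust21}. The new
ingredient is a comparison principle: a psh solution of this flow that starts
between two K\"ahler-Ricci flows stays between them, and exists as long as they
do. No curvature assumption is made on the two K\"ahler flows.

In Section~\ref{sec:proofs} we let the two K\"ahler flows merge. This exhibits the
cometric of $\om_t$ as a uniform limit of psh functions, and the main results
follow.

\section{Preliminaries}\label{sec:prelim}

We denote by $H_X$ the cometric of $\om_X$. The letter $C$ stands for a positive
constant depending only on $X$, $\om_X$ and $T$, which may change from line to
line.

\subsection{Singular cometrics}

Let $T$ have nonnegative bisectional curvature. In a chart, convolution in the
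variable $x$ gives smooth psh cometrics decreasing to $H_0$. Hence $H_0(x,\cdot)$
is a semipositive hermitian form at every point, and $\log H_0$ and
$\log\det H_0$ are psh \cite{Rau15}. Since $H_0$ is upper semicontinuous, it is
bounded by $CH_X$. Therefore
\begin{equation}\label{eq:basic}
T^n=e^{-\psi}\om_X^n,\qquad C^{-1}e^{\psi}H_X\le H_0\le CH_X,
\end{equation}
with $\psi$ quasi-psh. As $e^{-\psi}$ is integrable, the openness theorem
\cite{GZh15} gives $e^{-\psi}\in L^p$ for some $p>1$. It follows that $\f$ is
H\"older continuous \cite{Kol08}.

\begin{lem}\label{lem:remove}
A cometric with bounded measurable coefficients which satisfies \emph{(B)}, or
\emph{(O)}, outside a proper analytic subset $Z$ satisfies the same condition on
$X$.
\end{lem}

\begin{proof}
For (B) this is the extension theorem for locally bounded psh functions. For (O),
assume locally that $Z\subset\{f=0\}$ with $f\not\equiv0$ holomorphic, and set
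$u_k=k^{-1}\log|f|^2$. Choose a smooth function $\chi\ge0$ with $\chi=0$ on
$(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Let $\Theta$ be smooth and convex,
zero near $-\infty$ and affine near $+\infty$, with $\Theta''\ge|\chi''|$.

Then $\chi(u_k)\to1$ in $W^{1,1}_{\rm loc}$, and
$\pm dd^c\chi(u_k)\le dd^c\Theta(u_k)$. The local mass of the right-hand side
tends to $0$, because $\Theta(u_k)\to\Theta(0)$ in $L^1_{\rm loc}$. Test (O)
against $\phi\,\chi(u_k)$, where $\phi\ge0$ is a test function, and let
$k\to\infty$.
\end{proof}

\begin{exa}\label{exa:poly}
Consider a polyhedral metric inducing the topology of $X$, which is flat K\"ahler
outside a hypersurface $Z$. Assume that at generic points of $Z$ it is modelled
on
\[
|z_1|^{2\beta-2}|dz_1|^2+\sum_{j\ge2}|dz_j|^2,\qquad 0<\beta\le1.
\]
Such metrics on projective spaces are constructed in \cite{CHL05,Pan09}. Near
each point, a multiple of the squared distance to that point is a continuous
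potential. The cometric is psh off $Z$, and locally bounded outside an analytic
set of codimension two, so it is bounded. Hence the metric defines a current
$T\ge c\,\om_X$, whose class is K\"ahler by Richberg's regularization theorem.
Thus $T$ is as in Corollary~\ref{corC}.
\end{exa}

\begin{exa}
Let $S$ be $\PP^1$ with any singular K\"ahler metric of nonnegative curvature.
The product metric on $S^n$ satisfies (O), and it descends to
$S^n/\mathfrak S_n=\PP^n$ with continuous potentials and bounded cometric. By
Lemma~\ref{lem:remove}, the quotient has nonnegative curvature operator. Its
singularities are dense if those of $S$ are.
\end{exa}

\subsection{Regularization}

The following is the classical averaging over automorphisms, applied to
cometrics. It is the only step of the proof of $(iii)\Rightarrow(i)$ in which
$(iii)$ is used.

\begin{prop}\label{prop:reg}
Assume that $TX$ is a quotient of a flat unitary bundle. There are smooth positive
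definite cometrics $P^\delta$, for $0<\delta\le\delta_0$, such that:
\begin{enumerate}[label=$(\alph*)$]
\item $P^\delta$ satisfies \emph{(B)}, and also \emph{(O)} if $H_0$ does;
\item $P^\delta$ decreases to $H_0$ everywhere as $\delta$ decreases to $0$;
\item if $H$ is a continuous positive definite cometric with $H_0\le H$ almost
everywhere, and if $\lambda>1$, then $P^\delta\le\lambda H$ for small $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde X$ be the universal cover of $X$. The hypothesis provides a unitary
representation $E$ of $\pi_1(X)$ and an equivariant linear map from $E$ to the
holomorphic vector fields on $\tilde X$, whose image spans every tangent space.
These vector fields are bounded for the lift of $\om_X$, hence complete. For
$V\in E$, let $\sigma_V$ be the time-one map of the corresponding field, and let
$\hat\sigma_V$ be the induced automorphism of $T^*\tilde X$. It is linear on the
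fibres and holomorphic in $V$.

Fix a smooth radial probability density $\rho$ supported in the unit ball of $E$,
and put
\[
P^\delta=\int_E H_0\circ\hat\sigma_{\delta V}\;\rho(V)\,dV .
\]
This cometric descends to $X$ because the representation is unitary. For some
$\delta_0>0$, the map $V\mapsto\sigma_V(x)$ is a submersion on
$\{|V|<2\delta_0\}$ for every $x$. Thus $P^\delta$ is obtained by integrating
$H_0$ against a smooth kernel, and it is smooth and positive definite.

Conditions (B) and (O) are preserved by biholomorphisms and by averages, which
gives $(a)$. The function $V\mapsto H_0(\hat\sigma_V(x,\xi))$ is psh, which gives
$(b)$. In $(c)$, $P^\delta$ is at most the same average of $H$, and this tends to
$H$ uniformly.
\end{proof}

\subsection{The flow starting from a current}

We use the following result of \cite{ST17,GZ17,DNL17}. Let $t_{\max}$ be the
supremum of the times for which $[\om_X]-t[\Ric(\om_X)]$ is a K\"ahler class.

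\begin{thm}\label{thm:flow}
Let $\f$ be continuous and $\om_X$-psh. There is a unique continuous function
$\f_t$ on $X\times[0,t_{\max})$, equal to $\f$ at $t=0$ and smooth for $t>0$, such
that
\[
\om_t:=\om_X-t\Ric(\om_X)+dd^c\f_t>0
\quad\text{and}\quad
\om_t^n=e^{\dot\f_t}\om_X^n\qquad(t>0).
\]
If $\f^j$ are smooth K\"ahler potentials converging uniformly to $\f$, their flows
converge to $\f_t$ in $C^\infty_{\rm loc}(X\times(0,t_{\max}))$.
\end{thm}

The forms $\om_t$ solve \eqref{eq:krf}. We write $H_t$ for their cometrics, $R_t$
for their scalar curvature, and $\Delta_t=\tr_{\om_t}dd^c$.

\section{A priori estimates down to time zero}\label{sec:apriori}

In this section $T$ has nonnegative bisectional curvature. Our goal is
Theorem~\ref{thm:twosided}.

\subsection{Lower bound for the metric}

The first lemma is the case $\psi_+=0$ of the estimates of \cite{DGGZ25}, adapted
to the untwisted flow.

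\begin{lem}\label{lem:lower}
There is $t_0\in(0,t_{\max})$ such that, for $0<t\le t_0$,
\[
\om_t\ge C^{-1}\om_X,\qquad R_t\ge-C,\qquad \om_t^n\le e^{Ct}\,T^n .
\]
\end{lem}

\begin{proof}
Choose smooth functions $\psi_j$ decreasing to $\psi$ with
$dd^c\psi_j\ge-C\om_X$ \cite{Dem92}. By Yau's theorem there are K\"ahler forms
$\om^j=\om_X+dd^c\f^j$ with
\[
(\om^j)^n=e^{c_j-\psi_j}\om_X^n,\qquad \sup\f^j=\sup\f .
\]
Here $c_j\to0$ and the densities converge in $L^p$. Hence $\f^j\to\f$ uniformly
\cite{Kol03}.

Since $\Ric(\om^j)\ge-C\om_X$, the Chern-Lu inequality gives, for a fixed large
constant $A$,
\[
\Delta_{\om^j}\big(\log\tr_{\om^j}\om_X-A\f^j\big)\ge\tr_{\om^j}\om_X-nA .
\]
The maximum principle yields $\om^j\ge C^{-1}\om_X$. The scalar curvature of
$\om^j$ is therefore at least $-C$.

Along the smooth flow starting from $\om^j$ we have
\[
(\partial_t-\Delta_t)\log\tr_{\om_t}\om_X\le C\tr_{\om_t}\om_X,\qquad
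(\partial_t-\Delta_t)R_t\ge0,\qquad \partial_t\om_t^n=-R_t\,\om_t^n .
\]
The first inequality bounds $\tr_{\om_t}\om_X$ on a time interval independent of
$j$, by comparison with an ordinary differential equation. The other two relations
give $R_t\ge-C$ and $\om_t^n\le e^{Ct}(\om^j)^n\le e^{Ct+c_j}T^n$. Now let
$j\to\infty$ and use Theorem~\ref{thm:flow}.
\end{proof}

\subsection{Strong convergence}

For two cometrics $P$ and $H$, positive definite at $x$, set
\[
m(P,H)(x)=\max\Big\{0,\ \max_{\xi\ne0}\log\frac{P(x,\xi)}{H(x,\xi)}\Big\}.
\]
This satisfies $m(P,H)\le m(P,K)+m(K,H)$.

\begin{lem}\label{lem:jensen}
For $0<t\le t_0$,
\[
\int_X\big(m(H_0,H_t)+m(H_t,H_0)\big)\,\om_t^n\le C\sqrt t .
\]
\end{lem}

\begin{proof}
Let $a_1,\dots,a_n$ be the eigenvalues of $T$ with respect to $\om_t$, defined
almost everywhere. Put $\theta(a)=a-1-\log a\ge0$. Then
\[
\int_X\sum_i\theta(a_i)\,\om_t^n
=n\int_X(T-\om_t)\wedge\om_t^{n-1}+\int_X\log\frac{\om_t^n}{T^n}\;\om_t^n\le Ct .
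\]
Indeed the first term is an intersection number of size $O(t)$, and the second is
bounded by Lemma~\ref{lem:lower}.

We have $\theta(a)\ge(\sqrt a-1)^2$, and so
$|\log a|\le\theta(a)+2\sqrt{\theta(a)}$. The integrand in the statement is at
most $\sum_i|\log a_i|$. We conclude by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Two-sided bounds}

The next lemma propagates integral bounds forward in time.

\begin{lem}\label{lem:L1}
Let $P$ be a smooth positive definite cometric. There is a constant $C_P$ such
that, for $0<s<t\le t_0$,
\begin{equation}\label{eq:L1a}
\int_X m(H_t,e^{C_Pt}P)\,\om_t^n\le C\int_X m(H_s,P)\,\om_s^n .
\end{equation}
If $P$ is psh, then also
\begin{equation}\label{eq:L1b}
\int_X m(P,H_t)\,\om_t^n\le C\int_X m(P,H_s)\,\om_s^n .
\end{equation}
\end{lem}

\begin{proof}
Let $v\ge0$ solve $(\partial_t-\Delta_t)v=0$ for $t>s$, with continuous initial
value at time $s$. Then
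\[
\frac{d}{dt}\int_Xv\,\om_t^n=-\int_XR_t\,v\,\om_t^n\le C\int_Xv\,\om_t^n .
\]
It is thus enough to bound each left-hand integrand by the solution $v$ whose
initial value is the corresponding right-hand integrand.

If $\alpha$ is a local holomorphic $1$-form without zeros, the Bochner formula
and \eqref{eq:krf} give
\begin{equation}\label{eq:bochner}
(\partial_t-\Delta_t)\log H_t(\alpha,\alpha)\le0,
\end{equation}
with equality at the points where $\alpha$ has vanishing covariant derivative for
$\om_t$.

For \eqref{eq:L1b}, fix $\e>0$ and consider $\log(P/H_t)-v-\e t$ on
$\PP(T^*X)\times[s,t_0]$. Suppose that its maximum is attained at $(x,[\xi],t)$
with $t>s$. Extend $\xi$ to a holomorphic form $\alpha$ with vanishing
$\om_t$-covariant derivative at $x$, and evaluate the function on $\alpha$. Since
$\log P(\alpha,\alpha)$ is psh, the operator $\partial_t-\Delta_t$ gives at most
$-\e$ at $(x,t)$. This is impossible at a maximum. Letting $\e\to0$, we get
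$\log(P/H_t)\le v$.

For \eqref{eq:L1a}, consider $\log(H_t/P)-v-C_Pt$. This time choose $\alpha$ with
vanishing covariant derivative at $x$ for the Chern connection of $P$. At $x$,
the form $dd^c\log P(\alpha,\alpha)$ is then bounded in terms of the curvature of
$P$. By Lemma~\ref{lem:lower}, so is $\Delta_t\log P(\alpha,\alpha)$. In view of
\eqref{eq:bochner}, a maximum at a time $t>s$ is impossible if $C_P$ is large.
\end{proof}

\begin{thm}\label{thm:twosided}
Assume that $TX$ is a quotient of a flat unitary bundle. For every
$\delta\le\delta_0$ there is a constant $C_\delta$ such that
\[
H_0\le H_t\le e^{C_\delta t}P^\delta\qquad\text{for }0<t\le t_0 .
\]
\end{thm}

\begin{proof}
Since $P^\delta\ge H_0$, we have $m(H_s,P^\delta)\le m(H_s,H_0)$. Apply
\eqref{eq:L1a} to $P^\delta$ and let $s\to0$. By Lemma~\ref{lem:jensen} the
right-hand side tends to $0$, which proves the upper bound.

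Next, \eqref{eq:L1b} together with Lemmas~\ref{lem:lower} and~\ref{lem:jensen}
gives
\[
\int_Xm(H_0,H_t)\,\om_t^n\le\int_Xm(P^\delta,H_t)\,\om_t^n
\le C\int_Xm(P^\delta,H_0)\,T^n+C\sqrt s .
\]
As $\delta\to0$, the function $m(P^\delta,H_0)$ tends to $0$ almost everywhere. By
\eqref{eq:basic} it is dominated by $C-\psi$, which is integrable for $T^n$
because $e^{-\psi}\in L^p$. Letting $s$ and $\delta$ tend to $0$, we obtain
$H_0\le H_t$ almost everywhere. By Proposition~\ref{prop:reg} $(b)$ and $(c)$, the
inequality holds everywhere.
\end{proof}

\section{A comparison principle for cometrics}\label{sec:comparison}

In this section all cometrics are smooth and positive definite, and $X$ is any
compact K\"ahler manifold.

\subsection{The flow as a scalar equation}

Let $(x,\xi)$ be canonical coordinates on $T^*X$. For a hermitian form $B$ on a
tangent space of $T^*X$, put
\[
q(B)=\sum_{k,l}\big(B_{x_k\bar x_l}B_{\xi_k\bar\xi_l}
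-B_{x_k\bar\xi_l}B_{\xi_k\bar x_l}\big).
\]
This is the square of the Poisson bivector
$\sum_k\partial_{x_k}\wedge\partial_{\xi_k}$ for the form induced by $B$, so it
does not depend on the coordinates. The Poisson bracket of two linear forms is
\[
\{a\cdot dx+b\cdot d\xi,\ a'\cdot dx+b'\cdot d\xi\}=a\cdot b'-b\cdot a' .
\]
Expanding the definition of $q$ gives
\begin{equation}\label{eq:squares}
q\Big(\sum_r|\ell_r|^2\Big)=\sum_{r<r'}|\{\ell_r,\ell_{r'}\}|^2 .
\end{equation}

For a cometric $P$, set $\Q(P)=q(dd^cP)$. This is again a hermitian form in $\xi$,
with coefficients
\begin{equation}\label{eq:Q}
\Q(P)^{i\bar j}=P^{k\bar l}\partial_k\partial_{\bar l}P^{i\bar j}
-\partial_kP^{i\bar l}\,\partial_{\bar l}P^{k\bar j}.
\end{equation}
At a point where $P^{i\bar j}=\delta_{ij}$, write
$A_{kl}=\partial_kP^{i\bar l}\xi_i$. Then
\[
\Q(P)=S(\xi)+\tfrac12\sum_{k,l}|A_{kl}-A_{lk}|^2,
\]
where $S$ is the second Chern-Ricci curvature, and $A_{kl}-A_{lk}$ is, up to sign,
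the torsion paired with $\xi$. Hence
\begin{equation}\label{eq:hcf}
\partial_tP_t=\Q(P_t)
\end{equation}
is the hermitian curvature flow studied by Ustinovskiy. The expression
\eqref{eq:Q}, and its relation to Lie brackets on homogeneous manifolds, are also
due to him \cite{Ust20}. The cometric of a K\"ahler-Ricci flow solves
\eqref{eq:hcf}.

\begin{thm}[\cite{Ust19,Ust21}]\label{thm:ust}
For every initial cometric, \eqref{eq:hcf} has a unique smooth solution on a
maximal time interval. If the initial cometric is Griffiths semipositive, or dual
Nakano semipositive, then so is the solution. In other words, \emph{(B)} and
\emph{(O)} are preserved.
\end{thm}

\subsection{Comparison with K\"ahler flows}

Equation \eqref{eq:hcf} is a degenerate parabolic equation for psh functions. The
next lemma shows that it remains monotone when one of the two functions is
K\"ahler, whatever its curvature.

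\begin{lem}\label{lem:algebra}
Let $B\ge0$, and let $B'$ be the complex Hessian of a K\"ahler cometric at a point
of $T^*X$. If $B\le B'$, then $q(B)\le q(B')$. If $B\ge B'$, then $q(B)\ge q(B')$.
\end{lem}

\begin{proof}
By \eqref{eq:squares}, $q$ is nonnegative and nondecreasing on semipositive forms.
This proves the first assertion.

For the second, we may assume $B>0$ by continuity. In suitable normal coordinates
of the K\"ahler metric,
\[
B'=\sum_k\theta_k|dx_k|^2+\sum_k|d\xi_k|^2,\qquad q(B')=\sum_k\theta_k,
\]
with $\theta_k$ real. Let $I=\{k:\theta_k>0\}$. Let $N$ be the subspace on which
$dx_k=0$ for all $k\notin I$, and let $\pi$ be the $B$-orthogonal projection onto
$N$. For $k\in I$ put
\[
\ell_k=\sqrt{\theta_k}\,dx_k\circ\pi,\qquad \ell'_k=d\xi_k\circ\pi .
\]
Then
\[
B\ge\pi^*B\ge\pi^*B'\ge\sum_{k\in I}\big(|\ell_k|^2+|\ell_k'|^2\big).
\]
Since $\pi$ is the identity on $N$, the forms $\ell_k$ and $\ell'_k$ differ from
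$\sqrt{\theta_k}\,dx_k$ and $d\xi_k$ by combinations of the $dx_l$ with
$l\notin I$. These $dx_l$ have zero bracket with each other, with $dx_k$ and with
$d\xi_k$. Hence $\{\ell_k,\ell'_k\}=\sqrt{\theta_k}$, and \eqref{eq:squares} gives
\[
q(B)\ge\sum_{k\in I}\theta_k\ge q(B').\qedhere
\]
\end{proof}

\begin{prop}\label{prop:compare}
Let $P_t$ be a psh solution of \eqref{eq:hcf} and let $K_t$ be the cometric of a
K\"ahler-Ricci flow, both smooth on $X\times[0,t_1]$. If $P_0\le K_0$, then
$P_t\le K_t$ for all $t$. If $P_0\ge K_0$, then $P_t\ge K_t$ for all $t$.
\end{prop}

\begin{proof}
Choose $L>0$ with $2|\partial_tK|<LK$ for $\xi\ne0$. Let $\eta=\e e^{Lt}$, where
$\e>0$ is so small that $\eta<1$ on $[0,t_1]$.

Assume $P_0\le K_0$. Suppose that the inequality $P<(1+\eta)K$ fails for the first
time at $(x,\xi,t)$, with $\xi\ne0$. Then $t>0$, and at this point
\[
dd^cP\le(1+\eta)\,dd^cK,\qquad \partial_tP\ge(1+\eta)\partial_tK+L\eta K .
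\]
By Lemma~\ref{lem:algebra}, $\partial_tP\le(1+\eta)^2\partial_tK$. Therefore
$LK\le(1+\eta)\partial_tK$, which contradicts the choice of $L$.

Assume $P_0\ge K_0$. Where the inequality $P>(1-\eta)K$ first fails, we get in the
same way
\[
(1-\eta)^2\partial_tK\le\partial_tP\le(1-\eta)\partial_tK-L\eta K .
\]
Thus $LK\le(1-\eta)\partial_tK$, again a contradiction. In both cases we conclude
by letting $\e\to0$.
\end{proof}

\subsection{Existence time}

\begin{prop}\label{prop:extend}
Let $P_t$ be a psh solution of \eqref{eq:hcf} on $[0,t_1)$, with $0<t_1<\infty$.
If $\Lambda^{-1}H_X\le P_t\le\Lambda H_X$ for some constant $\Lambda$, then the
solution extends beyond $t_1$.
\end{prop}

\begin{proof}
By \eqref{eq:Q}, each coefficient of $P$ in a chart solves a scalar equation. Its
principal part $\partial_t-P^{k\bar l}\partial_k\partial_{\bar l}$ is uniformly
parabolic, and its right-hand side is quadratic in the first derivatives of $P$.
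Suppose that these derivatives are bounded on a parabolic cylinder. The
Krylov-Safonov estimate makes $P$ H\"older continuous, the $W^{2,p}$ estimates do
the same for $\nabla P$, and Schauder theory bounds all derivatives on a smaller
cylinder. It is thus enough to bound $|\nabla P|$, computed with respect to
$\om_X$.

Suppose that there is no such bound. Choose $(x_j,s_j)$ with
\[
N_j:=|\nabla P|(x_j,s_j)=\max_{X\times[0,s_j]}|\nabla P|\longrightarrow\infty .
\]
Then $s_j\to t_1$, and we may assume that $x_j$ converges in a fixed chart. The
matrix-valued functions
\[
(y,s)\longmapsto P\big(x_j+N_j^{-1}y,\ s_j+N_j^{-2}s\big),\qquad s\le0,
\]
solve the same system. They satisfy uniform two-sided bounds and have bounded
gradient, on domains that exhaust $\C^n\times(-\infty,0]$.

By the interior estimates, a subsequence converges smoothly. At $s=0$ the limit
$P_\infty$ has nonzero gradient at the origin. But for each $\xi$, the function
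$y\mapsto P_\infty(y,\xi)$ is bounded and psh on $\C^n$, hence constant. This is a
contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Preservation of the curvature}

We first prove the equivalence in Theorem~\ref{thmA}. Clearly $(i)$ implies $(ii)$.

Assume $(ii)$. By Mok's theorem \cite{Mok88}, the universal cover of $X$ with the
given metric is holomorphically isometric to $\C^k\times M$, where $M$ is
biholomorphic to a hermitian symmetric space of compact type. Deck transformations
are holomorphic isometries that preserve this splitting. They act unitarily on
$\C^k\oplus H^0(M,TM)$, where the second summand has the $L^2$ norm. These vector
fields span every tangent space, so $(iii)$ holds.

Assume $(iii)$, and fix $t\in(0,t_{\max})$. Let $\lambda>1$ and $\tau\in(0,t_0]$
satisfy $\tau+\lambda t<t_{\max}$. By Theorem~\ref{thm:twosided} we have
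$H_0\le H_\tau$. Proposition~\ref{prop:reg} then provides $\delta$ with
$P^\delta\le\lambda H_\tau$. By Theorem~\ref{thm:twosided} again, there is
$s\in(0,\tau)$ with $H_s\le\lambda P^\delta$. Thus
\[
\lambda^{-1}H_s\le P^\delta\le\lambda H_\tau .
\]

Let $P_u$ be the solution of \eqref{eq:hcf} starting from $P^\delta$. It is psh by
Theorem~\ref{thm:ust}. Since $\Q$ is quadratic, $\lambda^{-1}H_{s+u/\lambda}$ and
$\lambda H_{\tau+\lambda u}$ are cometrics of K\"ahler-Ricci flows. Both are smooth
for $0\le u\le t$. Proposition~\ref{prop:compare} gives
\begin{equation}\label{eq:sandwich}
\lambda^{-1}H_{s+u/\lambda}\le P_u\le\lambda H_{\tau+\lambda u}
\end{equation}
for all $u\le t$ at which $P_u$ is defined. By Proposition~\ref{prop:extend}, $P_u$
is defined on the whole of $[0,t]$.

Take $u=t$ in \eqref{eq:sandwich}, and let $\lambda\to1$ and $\tau\to0$. Both
outer terms converge uniformly to $H_t$. So $H_t$ is a uniform limit of cometrics
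satisfying (B), and it satisfies (B) itself. This proves $(i)$.

If $H_0$ satisfies (O), then so do $P^\delta$ and $P_u$. Condition (O) is closed
under uniform limits, so $\om_t$ has nonnegative curvature operator. \qed

\subsection{Gromov-Hausdorff convergence}\label{sec:GH}

We identify real tangent vectors with vectors of type $(1,0)$, and define at every
point
\[
|v|_T^2=\sup_\xi\big(2\operatorname{Re}\xi(v)-H_0(x,\xi)\big)\in[0,+\infty].
\]
The same formula with $H_t$ gives the norm $|v|_t$ of $\om_t$. We let $d_T(x,y)$ be
the infimum of $\int|\dot\gamma|_T$ over all Lipschitz paths from $x$ to $y$. The
next statement completes the proof of Theorem~\ref{thmA}.

\begin{prop}\label{prop:GH}
Assume $(iii)$. As $t$ decreases to $0$, $H_t$ decreases to $H_0$ everywhere, and
$d_t$ increases uniformly to $d_T$. Moreover $C^{-1}d_X\le d_T\le Cd_X^{\alpha}$
for some $\alpha>0$.
\end{prop}

\begin{proof}
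By $(i)$ we have $\Ric(\om_t)\ge0$, so $H_t$ is nondecreasing in $t$. By
Theorem~\ref{thm:twosided}, its limit at $t=0$ lies between $H_0$ and every
$P^\delta$. The limit is therefore $H_0$, and $|v|_t$ increases to $|v|_T$.

For the upper bound we use the argument of \cite{Li21}. Let $2\alpha\in(0,1)$ be a
H\"older exponent of $\f$. Integration by parts gives
\[
\int_{B_r}T\wedge\om_X^{n-1}\le Cr^{2n-2+2\alpha}
\]
for all balls $B_r$ of $\om_X$. The function $f=d_t(x,\cdot)$ satisfies
$|df|^2_{\om_X}\le C\tr_{\om_X}\om_t\le C\tr_{\om_X}T$. By Morrey's lemma,
$d_t\le Cd_X^\alpha$. The lower bound $d_t\ge C^{-1}d_X$ for $t\le t_0$ follows from
Lemma~\ref{lem:lower}.

Hence $d_t$ converges uniformly to a distance $d_0$, and $d_0\le d_T$. For the
reverse inequality, let $\gamma_t:[0,1]\to X$ be minimizing geodesics of $\om_t$
from $x$ to $y$. They are uniformly Lipschitz for $\om_X$, so they converge along a
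sequence $t\to0$ to a Lipschitz path $\gamma$. For each fixed $s>0$,
\[
\int|\dot\gamma|_s\le\liminf_{t\to0}\int|\dot\gamma_t|_s
\le\liminf_{t\to0}\int|\dot\gamma_t|_t=d_0(x,y).
\]
Letting $s\to0$, monotone convergence gives $d_T(x,y)\le d_0(x,y)$.
\end{proof}

\subsection{Positive curvature}

We prove Theorem~\ref{thmB} by Mori's method. We use the following theorem
\cite[Corollary~0.4]{CMS02}: a uniruled projective manifold of dimension $n$ is
$\PP^n$ if every rational curve through a general point has anticanonical degree
at least $n+1$.

Let $U$ be a coordinate ball over which $e^{-\e|z|^2}H_0$ is psh. The current
$dd^c\log\det H_0$ is positive and represents $2\pi c_1(X)$. On $U$ it dominates
$n\e\,dd^c|z|^2$. By \cite{Bou02}, $-K_X$ is big. So $X$ is Moishezon and K\"ahler,
hence projective, and it is uniruled by \cite{MM86}.

Choose a general point $x\in U$ at which $H_0$ is positive definite. Let
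$h:\PP^1\to X$ be a nonconstant holomorphic map whose image contains $x$, and let
$L\subset h^*T^*X$ be a line subbundle. The restriction of $H_0$ to $L$ is not
identically zero, so it is a singular metric on $L$. Its curvature is nonpositive,
and is at most $-\e\,h^*dd^c|z|^2$ on $h^{-1}(U)$. Thus $\deg L<0$.

It follows that $h^*TX=\bigoplus\mathcal O(a_i)$ with all $a_i\ge1$. Since
$dh\ne0$, one of the $a_i$ is at least $2$. Hence $\deg h^*(-K_X)\ge n+1$, and
$X\simeq\PP^n$. The last assertion follows from Theorem~\ref{thmA}. \qed

\subsection{Geometric singularities and rigidity}

\begin{proof}[Proof of Corollary~\ref{corC}]
Since $\f$ is continuous, neither $T$ nor $T^n$ charges $Z$. So $T$ is a singular
K\"ahler metric. Its cometric is bounded, and Lemma~\ref{lem:remove} shows that
Theorem~\ref{thmA} applies. It remains to prove that $d_T$ restricts on
$\Omega=X\setminus Z$ to the Riemannian distance $d_\Omega$ of $T|_\Omega$. Clearly
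$d_T\le d_\Omega$.

Fix $x_0\in\Omega$ and let $f=d_\Omega(x_0,\cdot)$, so that $|df|_T\le1$ on
$\Omega$. The set $Z$ has real codimension at least two. The Morrey argument above,
applied to truncations of $f$, therefore shows that $f$ extends to a continuous
function in $W^{1,2}(X)$; see also \cite[Theorem~A]{DGGZ25}.

Since $\om_t^{n-1}\le T^{n-1}$, we have $|df|_t^2\,\om_t^n\le|df|_T^2\,T^n\le T^n$.
Also $|df|_t\to|df|_T$ almost everywhere. By dominated convergence,
\[
\int_X(|df|_t-1)_+\,\om_t^n\longrightarrow0\qquad\text{as }t\to0 .
\]
The metrics $\om_t$ have nonnegative Ricci curvature, and bounded diameter and
volume. The segment inequality \cite[Theorem~2.11]{CC96}, applied to smooth
approximations of $f$, gives
\[
\int_{X\times X}\big(|f(x)-f(y)|-d_t(x,y)\big)_+\,\om_t^n(x)\,\om_t^n(y)
\le C\int_X(|df|_t-1)_+\,\om_t^n .
\]
Letting $t\to0$ and using continuity, we find that $f$ is $1$-Lipschitz for $d_T$.
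Hence $d_\Omega\le d_T$. Finally $\Omega$ is dense in the compact space $(X,d_T)$,
which is therefore its completion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
The manifold $X$ is simply connected and $TX$ is globally generated, so
Theorem~\ref{thmA} applies. By \cite{Mok88}, each $(X,\om_t)$ is a K\"ahler product
whose factors are of two kinds: projective spaces with some K\"ahler metrics, and
irreducible hermitian symmetric spaces of rank at least two with symmetric metrics.

The factors have $b_2=1$. The projections onto them are thus the contractions
defined by the extremal rays of the nef cone of $X$, and they do not depend on $t$.
So $\om_t$ is a product of K\"ahler-Ricci flows. On a factor of rank at least two
the metrics are Einstein, so the flow evolves by homotheties. Letting $t\to0$
proves the result.
\end{proof}

\begin{thebibliography}{BCRW19}

\bibitem[Ban84]{Ban84} S. Bando, \emph{On the classification of three-dimensional
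compact Kaehler manifolds of nonnegative bisectional curvature}, J. Differential
Geom. 19 (1984).

\bibitem[BCRW19]{BCRW19} R. Bamler, E. Cabezas-Rivas, B. Wilking, \emph{The Ricci
flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).

\bibitem[Ber09]{Ber09} B. Berndtsson, \emph{Curvature of vector bundles associated
to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle},
Internat. J. Math. 13 (2002).

\bibitem[CC96]{CC96} J. Cheeger, T. Colding, \emph{Lower bounds on Ricci curvature
and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CD20]{CD20} R. Conlon, A. Deruelle, \emph{Expanding K\"ahler-Ricci
solitons coming out of K\"ahler cones}, J. Differential Geom. 115 (2020).

\bibitem[CHL05]{CHL05} W. Couwenberg, G. Heckman, E. Looijenga, \emph{Geometric
structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101
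(2005).

\bibitem[CMS02]{CMS02} K. Cho, Y. Miyaoka, N. Shepherd-Barron,
\emph{Characterizations of projective space and applications to complex symplectic
manifolds}, Adv. Stud. Pure Math. 35 (2002).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DGGZ25]{DGGZ25} A. Deruelle, V. Guedj, H. Guenancia, A. Zeriahi,
\emph{K\"ahler-Ricci flows coming out of metric spaces}, arXiv preprint, November
2025.

\bibitem[DGL26]{DGL26} E. Di Nezza, V. Guedj, C. H. Lu, \emph{Geometric smoothing
by the K\"ahler-Ricci flow}, arXiv:2607.08325.

\bibitem[DNL17]{DNL17} E. Di Nezza, C. H. Lu, \emph{Uniqueness and short time
regularity of the weak K\"ahler-Ricci flow}, Adv. Math. 305 (2017).

\bibitem[GS18]{GS18} P. Gianniotis, F. Schulze, \emph{Ricci flow from spaces with
isolated conical singularities}, Geom. Topol. 22 (2018).

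\bibitem[GSS26a]{GSS26a} B. Guo, J. Song, J. Sturm, \emph{Geometric stability for
complex Monge-Amp\`ere equations}, arXiv:2609.28978.

\bibitem[GSS26b]{GSS26b} B. Guo, J. Song, J. Sturm, \emph{Ricci entropy, RCD
structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[GZ17]{GZ17} V. Guedj, A. Zeriahi, \emph{Regularizing properties of the
twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).

\bibitem[GZh15]{GZh15} Q. Guan, X. Zhou, \emph{A proof of Demailly's strong
openness conjecture}, Ann. of Math. 182 (2015).

\bibitem[Kap02]{Kap02} V. Kapovitch, \emph{Regularity of limits of noncollapsing
sequences of manifolds}, Geom. Funct. Anal. 12 (2002).

\bibitem[Ko\l03]{Kol03} S. Ko\l odziej, \emph{The Monge-Amp\`ere equation on
compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003).

\bibitem[Ko\l08]{Kol08} S. Ko\l odziej, \emph{H\"older continuity of solutions to
the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of
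compact K\"ahler manifolds}, Math. Ann. 342 (2008).

\bibitem[Lav23]{Lav23} L. Lavoyer, \emph{Ricci flow from spaces with edge type
conical singularities}, arXiv preprint, 2023.

\bibitem[Li21]{Li21} Y. Li, \emph{On collapsing Calabi-Yau fibrations}, J.
Differential Geom. 117 (2021).

\bibitem[LMPS15]{LMPS15} N. Lebedeva, V. Matveev, A. Petrunin, V. Shevchishin,
\emph{Smoothing 3-dimensional polyhedral spaces}, Electron. Res. Announc. Math.
Sci. 22 (2015).

\bibitem[Lot21]{Lot21} J. Lott, \emph{Comparison geometry of holomorphic
bisectional curvature for K\"ahler manifolds and limit spaces}, Duke Math. J. 170
(2021).

\bibitem[LT21]{LT21} M.-C. Lee, L.-F. Tam, \emph{K\"ahler manifolds with almost
nonnegative curvature}, Geom. Topol. 25 (2021).

\bibitem[MM86]{MM86} Y. Miyaoka, S. Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. 124 (1986).

\bibitem[Mok88]{Mok88} N. Mok, \emph{The uniformization theorem for compact
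K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J.
Differential Geom. 27 (1988).

\bibitem[Pan09]{Pan09} D. Panov, \emph{Polyhedral K\"ahler manifolds}, Geom.
Topol. 13 (2009).

\bibitem[Pet03]{Pet03} A. Petrunin, \emph{Polyhedral approximations of Riemannian
manifolds}, Turkish J. Math. 27 (2003).

\bibitem[Rau15]{Rau15} H. Raufi, \emph{Singular hermitian metrics on holomorphic
vector bundles}, Ark. Mat. 53 (2015).

\bibitem[Ric18]{Ric18} T. Richard, \emph{Canonical smoothing of compact Aleksandrov
surfaces via Ricci flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[Sim12]{Sim12} M. Simon, \emph{Ricci flow of non-collapsed three manifolds
whose Ricci curvature is bounded from below}, J. Reine Angew. Math. 662 (2012).

\bibitem[ST17]{ST17} J. Song, G. Tian, \emph{The K\"ahler-Ricci flow through
singularities}, Invent. Math. 207 (2017).

\bibitem[Ust19]{Ust19} Y. Ustinovskiy, \emph{The Hermitian curvature flow on
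manifolds with non-negative Griffiths curvature}, Amer. J. Math. 141 (2019).

\bibitem[Ust20]{Ust20} Y. Ustinovskiy, \emph{Hermitian curvature flow on complex
homogeneous manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).

\bibitem[Ust21]{Ust21} Y. Ustinovskiy, \emph{Lie-algebraic curvature conditions
preserved by the Hermitian curvature flow}, Math. Ann. 379 (2021).

\end{thebibliography}

\end{document}
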